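\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\RS}{\widehat{\mathbb C}}
\newcommand{\Hq}{\mathbf H}\newcommand{\db}{\bar\partial}
\newcommand{\E}{\mathcal E}\newcommand{\Sm}{\mathcal S}\newcommand{\M}{\mathcal M}
\newcommand{\Ca}{\mathcal C}\newcommand{\DD}{\mathsf D}\newcommand{\R}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ol}{\overline}\newcommand{\eps}{\varepsilon}

\title[Stable manifolds of postcritical sets]{Stable manifolds of postcritical sets and instability of critical quasicircle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

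\begin{document}

\begin{abstract}
We prove a stable manifold theorem for holomorphic maps defined only near their postcritical set. Under a backward stability condition, the local quasiconformal conjugacy class is an analytic Banach submanifold. Its codimension is at most the number of critical points, with equality in the absence of invariant line fields. No polynomial-like structure or renormalization is used. We verify the hypotheses for quasicircle maps with any irrational rotation number and any number of critical points, which proves Lim's structural instability conjecture. We also obtain transversality and universal parameter scaling in Lim's family of rational maps, and a local rigidity theorem for all irrationally neutral quadratic polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Hq\subset\C$ be a quasicircle, and call the two components of $\RS\setminus\Hq$ its \emph{sides}. The following maps motivate this paper.

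\begin{definition}
Let $f:\Hq\to\Hq$ be an orientation-preserving homeomorphism that extends holomorphically to a neighborhood of $\Hq$. For a side $Y$, a point $c\in\Hq$ is \emph{$Y$-critical} if $f^{-1}(\Hq)\cap Y$ accumulates at $c$. We call $f$ a \emph{critical quasicircle map} if each side $Y$ has a $Y$-critical point.
\end{definition}

When there is one critical point, these are the $(d_0,d_\infty)$-critical quasicircle maps of \cite{Lim24} with $d_0,d_\infty\ge2$. We always assume that the rotation number $\theta$ is irrational. By Petersen \cite{Pe04}, $f|_\Hq$ is then topologically conjugate to a rotation.

For periodic $\theta$, Lim \cite{Lim24} proved that the renormalization fixed point is hyperbolic with one unstable direction. The bound on the unstable dimension takes up most of that paper and comes from transcendental dynamics. It implies that, for pre-periodic $\theta$, conjugacy classes have codimension at most one. Lim conjectured that the codimension is always exactly one, so that critical quasicircle maps are structurally unstable. This was known for circle maps and near the fixed points. He also conjectured that the number of unstable directions of a renormalization fixed point is bounded by the number of critical orbits, and that his model family of rational maps is asymptotically self-similar.

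We deduce the first conjecture, for all irrational $\theta$, from a theorem about general postcritical sets.

\subsection{Polynomial-like and real maps}

Lyubich \cite{L99} showed that hybrid classes of quadratic-like maps are submanifolds of codimension one. Lin, Shen and Wang \cite{LSW} recently treated generalized polynomial-like maps. For analytic interval maps, the corresponding results are due to Avila, Lyubich and de Melo \cite{ALM} and to Clark and van Strien \cite{CvS}. All of these works use a Markov structure, such as a polynomial-like, puzzle or pruned polynomial-like extension.

\subsection{Rotational maps}

A thin neighborhood of a critical quasicircle has no proper restriction of this kind, since its boundary cuts through preimages of the curve. For such maps the manifold structure has come from hyperbolicity of renormalization. This is the case for critical circle maps \cite{Y03}, and for Siegel disks \cite{DLS} and quasicircles \cite{Lim24} of periodic type. Quasiconformal rigidity is known in bounded type \cite{McM98,AL22,Lim23b}.

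\subsection{The main result}

Let $\Omega\subset\C$ be bounded and open. Let $\E$ be the Banach space of functions holomorphic on $\Omega$ and continuous on $\ol\Omega$. Let $f\in\E$ be nowhere locally constant, and let $X\subset\Omega$ be a non-empty compact set with $f(X)\subset X$. Denote the critical points in $X$ by $c_1,\dots,c_m$ and their local degrees by $d_1,\dots,d_m$. Set
\[
\kappa=\sum_j(d_j-1),\qquad P=\ol{\{f^k(c_j):k\ge0,\ 1\le j\le m\}}.
\]

\begin{definition}
The set $X$ is \emph{tame} if it has a neighborhood $U\Subset\Omega$ such that the following hold.
\begin{enumerate}
\item[(T1)] $\partial X\subset P$, and every component of $\RS\setminus X$ meets $\RS\setminus\ol\Omega$.
\item[(T2)] For each compact $A\subset\ol U\setminus X$ there is $\rho>0$ with this property. For every orbit $z_0,\dots,z_k$ in $\ol U$ with $z_k\in A$, the inverse branch of $f^k$ along the orbit extends to the disk $B(z_k,\rho)$, with all intermediate images in $\Omega$.
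\item[(T3)] The points whose orbits leave $\ol U$ or enter the interior of $X$ are dense in $U$.
\end{enumerate}
\end{definition}

No expansion is required on $X$ itself. Condition (T2) is automatic for a restriction of a rational map whose other critical orbits stay away from $X$.

Write $f^*\nu=(\nu\circ f)\ol{f'}/f'$. We say that $f$ has \emph{no invariant line field near $X$} if, whenever $\nu\in L^\infty$ satisfies $f^*\nu=\nu$ on a neighborhood $V$ of $X$, it vanishes at almost every point whose orbit stays in $V$ and converges to $X$.

A \emph{quasiconformal vector field} is a continuous function $\alpha$ with $\db\alpha\in L^\infty$. Following \cite{L99,ALM}, we call a function $v$, holomorphic near $X$, \emph{horizontal} if some quasiconformal vector field $\alpha$ satisfies
\begin{equation}\label{hor}
\alpha\circ f-f'\alpha=v\ \text{ on }P,\qquad v^{(i)}(c_j)+f^{(i+1)}(c_j)\alpha(c_j)=0\quad(1\le i<d_j).
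\end{equation}
A holomorphic family $g_s$ with $g_0=f$ \emph{preserves $P$} if some holomorphic motion of $P$ conjugates $f$ to $g_s$ and takes each $c_j$ to a critical point of degree $d_j$.

\begin{thmx}[Stable manifold theorem]\label{A}
If $X$ is tame, then there is an analytic submanifold $\Sm$ of a neighborhood of $f$ in $\E$, containing $f$, with the following properties.
\begin{enumerate}
\item The codimension of $\Sm$ is at most $\kappa$. It equals $\kappa$ if $f$ has no invariant line field near $X$. The tangent space $T_f\Sm$ consists of the horizontal vectors in $\E$.
\item Every $g\in\Sm$ is conjugate to $f$ on a fixed neighborhood of $X$ by a quasiconformal map of $\C$. As $g\to f$, this map tends to the identity and its dilatation tends to one. The set $P$ moves holomorphically over $\Sm$.
\item Every holomorphic family $g_s$ in $\E$ that preserves $P$ lies in $\Sm$ for small $s$.
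\item For each neighborhood $V\Subset\Omega$ of $X$ there is $\eps>0$ such that $\Sm$ contains every $g$ with $\|g-f\|<\eps$ that is conjugate to $f$ on $V$ by a $(1+\eps)$-quasiconformal map of $\C$ moving points of $\Omega$ by less than $\eps$.
\end{enumerate}
\end{thmx}

We call $\Sm$ the \emph{local conjugacy class} of $f$. It lies in the submanifold $\E_f$ of maps whose critical points near $X$ keep the degrees $d_j$. This submanifold has codimension $\kappa-m$.

\begin{thmx}[Structural instability]\label{B}
Let $f:\Hq\to\Hq$ be a critical quasicircle map with $m$ critical points and any irrational rotation number. Suppose that $f\in\E$ and that $\ol\Omega$ contains neither side of $\Hq$. Then $\Hq$ is tame, and $f$ has no invariant line field near $\Hq$. Hence the local conjugacy class $\Sm$ has codimension exactly $m$ in $\E_f$.

If $m=1$, then in every holomorphic family in $\E_f$ that passes through $f$ and is not contained in $\Sm$ near $f$, there are maps arbitrarily close to $f$ with no invariant quasicircle through the critical point with irrational rotation number.
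\end{thmx}

The stable manifold of Lim's fixed point contains its conjugacy class. So Theorem \ref{B} gives a new proof that there is at most one unstable direction. In the same way, Theorem \ref{A} bounds the unstable dimension by $\kappa$ for \emph{any} hyperbolic renormalization fixed point that has a tame postcritical set and attracts its nearby quasiconformal conjugates. No transcendental extension is needed.

\subsection{Applications}

Let $F_c$ be the rational map of degree $d_0+d_\infty-1$ with fixed points $0$ and $\infty$ of local degrees $d_0$ and $d_\infty$, a critical point of full degree at $1$, and $F_c(1)=c$. For $\theta$ of bounded type, there is a unique $c(\theta)$ for which $F_{c(\theta)}$ has an invariant quasicircle through $1$, separating $0$ from $\infty$, with rotation number $\theta$ \cite{Lim23a,Lim23b}.

\begin{corx}[Transversality and universality]\label{C}
\leavevmode
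\begin{enumerate}
\item Suppose that $F_{c_*}$ has an invariant quasicircle through $1$, separating $0$ from $\infty$, with any irrational rotation number. Then the family $\{F_c\}$ is transverse at $c_*$ to the local conjugacy class of $F_{c_*}$.
\item Let $f$ be a $(d_0,d_\infty)$-critical quasicircle map with pre-periodic rotation number $\theta$. The unicritical maps near $f$ that restrict to such a map with rotation number $\theta$ form exactly the codimension one manifold $\Sm$.
\item In the setting of \textup{(2)}, let $\delta$ be the unstable eigenvalue of Lim's operator. Every holomorphic family $g_s$ in $\E_f$ that is transverse to $\Sm$ at $g_0=f$ contains parameters $s_n\sim a\delta^{-n}$, with $a\neq0$, whose critical point is periodic. This applies to $\{F_c\}$ at $c(\theta)$.
\end{enumerate}
\end{corx}

\begin{corx}[Neutral polynomials]\label{D}
Let $f(z)=e^{2\pi i\theta}z+z^2$ with $\theta$ irrational. Let $X$ be the union of $P$ and the bounded components of $\C\setminus P$, and let $\Omega$ be any bounded neighborhood of $X$. Every $g\in\E$ close to $f$ whose fixed point near $0$ has multiplier $e^{2\pi i\theta}$ is quasiconformally conjugate to $f$ on a neighborhood of $X$.
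\end{corx}

Here $\Omega$ may be far too small to support a quadratic-like restriction, and Cremer points are allowed. The closeness required depends on $\theta$, so the corollary is of a different nature from the rigidity of neutral towers in \cite{DLL}.

\subsection{Outline}

Part 1 proves Theorem \ref{A}. We cut off the equation \eqref{hor} near $X$. This creates an error on a band around $X$, which an orbit may visit many times. The number of visits has exponential tails, and this makes the linear problem Fredholm. Its solutions have $\db\alpha\in L^p$ rather than $L^\infty$, so the implicit function theorem does not apply. We use a Newton scheme in the style of Kolmogorov and Arnold, truncating the Beltrami coefficient at each step.

Part 2 verifies the hypotheses for quasicircles. The main point is that $f$ expands the hyperbolic metric of the sides. When $\theta$ has unbounded type, the gain near the critical points and the loss elsewhere are both of second order, and they have to be compared. Part 3 completes the proofs and states what remains open.

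\part{Stable manifolds}

\section{The linear equation}

In this part $X$ is tame. Write $U_r=\{z:\dist(z,X)<r\}$. After rescaling, we assume that $\ol U_5\subset U$ and that $\ol U_5\setminus X$ contains no critical points. Fix $p>12\max d_j$. Let $C_0$ be the space of continuous functions on $\C$ vanishing at $\infty$, and let $\Ca$ be the Cauchy transform, so that $\db\Ca\nu=\nu$. It is a compact operator from $L^p(\ol U_4)$ to $C_0$, and its values are H\"older continuous with exponent $1-2/p$.

\subsection{Visits}

Fix a compact set $A\subset\ol U_4\setminus X$. An orbit $z_0,\dots,z_k$ in $\ol U_4$ \emph{ends with its $j$th visit} if $z_k\in A$ and $z_i\in A$ for exactly $j$ indices $i$. For $w\in A$, let
\[
G_j(w)=\sum|(f^k)'(z_0)|^{-2},
\]
where the sum is over all such orbits, of any length, with $z_k=w$.

\begin{lemma}\label{visits}
There are $C>0$ and $\vartheta<1$, depending on $A$, such that $G_j\le C\vartheta^j$ on $A$.
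\end{lemma}

\begin{proof}
By (T2) and Cauchy's estimates, there is $\rho<\dist(A,X)/2$ such that, for every orbit in $\ol U_4$ ending at $w\in A$, the inverse branch $\xi$ is defined on $B(w,2\rho)$ with intermediate images in $U_5$. Cover $A$ by finitely many disks of radius $\rho/2$. By (T3), each contains a disk $W$ that some iterate $f^n$ maps into $X$ or out of $\ol U_5$.

Fix $w\in A$ and one of these disks $W\subset B(w,\rho)$. By Koebe's theorem, $|\xi'(w)|^2\le C\operatorname{area}\xi(W)$. Distinct branches of the same order have disjoint images of $W$, and so do branches whose orders differ by more than $n$. Hence $G:=\sum_jG_j\le C$ on $A$.

Let $\Lambda u(w)=\sum u(z_0)|(f^k)'(z_0)|^{-2}$, summed over the orbits in $\ol U_4$ that start in $A$ and first return to $A$ at $z_k=w$. Then $G_{j+1}=\Lambda G_j$, and $G_1\ge1$ because $k=0$ is allowed. So $\Lambda G=G-G_1\le(1-1/C)G$. Since $\Lambda$ is positive, $G_j\le\Lambda^{j-1}G\le C(1-1/C)^{j-1}$.
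\end{proof}

In particular, an orbit ending with its $j$th visit satisfies
\begin{equation}\label{der}
|(f^k)'(z_0)|^{-1}\le C\vartheta^{j/2}.
\end{equation}
Let $\sigma$ be supported in $A$. By a change of variables, the function $z_0\mapsto\sigma(j\text{th visit})$ has $L^p$ norm at most $(C\vartheta^j)^{1/p}\|\sigma\|_p$. Therefore
\begin{equation}\label{green}
\Big\|\sum_{\text{visits}}|\sigma(z_k)|\Big\|_p\le C\|\sigma\|_p.
\end{equation}
Thus the number $N(z_0)$ of visits made before leaving $\ol U_4$ belongs to $L^p$.

\subsection{The Fredholm property}

Fix a Lipschitz cutoff $0\le\chi\le1$, equal to $1$ on $U_1$ and supported in $\ol U_2$. For $\sigma\in L^p$ with compact support in $\ol U_4\setminus X$, set
\[
S\sigma=\sum_{k\ge0}(\chi f^*)^k\sigma.
\]
This converges in $L^p$ by \eqref{green}, and it vanishes on $X$.

Let $\M=\{\nu\in L^\infty:\nu=\chi f^*\nu\}$. By \eqref{green}, almost every orbit that stays in $\ol U_2$ converges to $X$. So $\M=0$ if $f$ has no invariant line field near $X$.

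Let $\mathcal W$ be the space of continuous functions $w$ that are supported in $\ol U_4$, are holomorphic near $X$, and have bounded $\db w$. For $\alpha\in C_0$ and $w\in\mathcal W$, consider the equation
\begin{equation}\label{cut}
\alpha=\frac{\chi\cdot\alpha\circ f-w}{f'}.
\end{equation}
To encode it, define
\begin{align*}
\sigma(\alpha,w)&=(\db\chi\cdot\alpha\circ f-\db w)/f',\\
\Gamma(\alpha,w)&=\big(w(c_j)-\alpha(f(c_j)),\,w'(c_j),\dots,w^{(d_j-2)}(c_j)\big)_{j\le m}\in\C^\kappa,\\
T(\alpha,w)&=\big(\alpha-\Ca S\sigma(\alpha,w),\,\Gamma(\alpha,w)\big)\in C_0\times\C^\kappa.
\end{align*}

\begin{lemma}\label{encode}
If $T(\alpha,w)=(\Ca\nu,0)$ with $\nu\in\M$, then \eqref{cut} holds.
\end{lemma}

\begin{proof}
We have $\db\alpha=\chi f^*\db\alpha+\sigma(\alpha,w)$. So the difference of the two sides of \eqref{cut} is holomorphic off the points $c_j$. It is bounded near each $c_j$, because $\Gamma=0$ and $\alpha$ is H\"older with exponent greater than $1-1/d_j$. It vanishes at $\infty$, so it is zero.
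\end{proof}

Write $L\alpha=\chi\cdot(\alpha\circ f)/f'$.

\begin{lemma}\label{series}
Let $\psi\in C_0$ vanish near $X$, with $\db\psi$ bounded and supported in $\ol U_4$. Then $\beta=\sum_{k\ge0}L^k\psi$ converges uniformly, and $T(\beta,0)=(\Ca S\db\psi,0)$.
\end{lemma}

\begin{proof}
Choose $A$ containing the supports of $\db\chi$, $\db\psi$ and $L\psi$. For $k\ge1$, the term $L^k\psi(z_0)$ vanishes unless $z_{k-1}$ is a visit. If it is the $j$th visit, the term is $O(\vartheta^{j/2})$ by \eqref{der}. So the partial sums $\beta_n$ are uniformly bounded and converge pointwise. With $\beta_{-1}=0$,
\[
\db\beta_n=\sum_{k=0}^n(\chi f^*)^k\big(\sigma(\beta_{n-k-1},0)+\db\psi\big).
\]
This is dominated by $CN$. Hence the convergence is uniform, and $\db\beta=S(\sigma(\beta,0)+\db\psi)$. Finally, $\beta=0$ on $X$, so $\Gamma(\beta,0)=0$.
\end{proof}

Let $Q$ be the cokernel of $T(\cdot,0):C_0\to C_0\times\C^\kappa$. Define $\ell:\E\to Q$ by $\ell(v)=[T(0,\chi v)]$.

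\begin{proposition}\label{fred}
The operator $T(\cdot,0)$ is injective with closed range, $\dim Q=\kappa$, and $\ell$ is onto.
\end{proposition}

\begin{proof}
The first component of $T(\cdot,0)$ is the identity minus a compact operator. So $T(\cdot,0)$ is Fredholm of index $-\kappa$.

Suppose that $T(\alpha,0)=0$. Then $\alpha=L\alpha$, and $\alpha$ vanishes at the critical values. By the H\"older bound it also vanishes at the critical points. Since $\alpha\circ f=f'\alpha$ on $X$, it vanishes on $P\supset\partial X$. It is holomorphic in the interior of $X$, so it vanishes on $X$. By $\alpha=L\alpha$, it vanishes at each non-precritical point whose orbit enters $X$ or leaves $\ol U_2$. These points are dense by (T3), so $\alpha=0$.

Next we show that the classes $[T(0,w)]$, $w\in\mathcal W$, fill $Q$. Subtracting $T(\gamma,0)$ from a given pair $(\gamma,a)$, we may assume the pair is $(\Ca S\sigma_0,a)$, with $\sigma_0$ bounded and supported in $\ol U_2\setminus U_1$. Put
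\[
w=\chi f'\cdot(\Ca\sigma_0+\varrho),\qquad\psi=(1-\chi)(\Ca\sigma_0+\varrho),
\]
where $\varrho$ is rational, vanishes at $\infty$, and has only poles of order at most $d_j-1$ at the points $c_j$. Its principal parts can be chosen so that $\Gamma(0,w)=a$. Then $T(0,w)=(\Ca S(\sigma_0-\db\psi),a)$, and Lemma \ref{series} removes the term containing $\psi$.

If $w\in\mathcal W$ vanishes near $X$, then Lemma \ref{series} with $\psi=w/f'$ gives $[T(0,w)]=0$. Now take any $w\in\mathcal W$. By (T1) and Runge's theorem, it is the uniform limit of functions $v_n\in\E$ on some neighborhood $V\subset U_1$ of $X$. Let $\chi_V$ be a cutoff supported in $V$ and equal to $1$ near $X$. Then
\[
[T(0,w)]-\ell(v_n)=[T(0,\chi_V(w-v_n))]\to0.
\]
So $\ell(\E)$ is dense in the finite-dimensional space $Q$.
\end{proof}

\subsection{Horizontal vectors}

Define $\Theta:\M\to Q$ by $\Theta(\nu)=[(\Ca\nu,0)]$.

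\begin{lemma}\label{horiz}
If $v\in\E$ is horizontal, then $\ell(v)\in\Theta(\M)$.
\end{lemma}

\begin{proof}
Take a compactly supported $\alpha_0$ satisfying \eqref{hor}, and set $\alpha_{n+1}=\chi\cdot(\alpha_n\circ f-v)/f'$. Quasiconformal vector fields have modulus of continuity $O(t\log(1/t))$. So by \eqref{hor} and induction, each $\alpha_n$ is a quasiconformal vector field that equals $\alpha_0$ on $P$. Moreover,
\[
\db\alpha_{n+1}=\chi f^*\db\alpha_n+\sigma(\alpha_n,\chi v).
\]
With $M_n=1+\max_{i\le n}\|\alpha_i\|_\infty$, it follows that
\begin{equation}\label{an}
|\db\alpha_n|\le\|\db\alpha_0\|_\infty+CM_nN.
\end{equation}
So the sequence $\alpha_n/M_n$ is precompact in $C_0$.

On $X$ we have $N=0$, and $\alpha_n=\alpha_0$ on $\partial X$. The maximum principle, applied to $\alpha_n-\Ca(1_X\db\alpha_n)$, bounds $\alpha_n$ on $X$ uniformly in $n$. Hence $\alpha_n(z)$ is bounded in $n$ whenever $z$ is not precritical and its orbit enters $X$ or leaves $\ol U_2$. If $M_n\to\infty$, some limit of $\alpha_n/M_n$ would have norm one and vanish on this dense set. So $M_n$ is bounded.

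A subsequence of the Ces\`aro means of $\alpha_n$ converges to a solution $\alpha$ of \eqref{cut} with $w=\chi v$ and $\Gamma(\alpha,w)=0$. The function $\nu=\db\alpha-S\sigma(\alpha,w)$ satisfies $\nu=\chi f^*\nu$, and $|\nu|\le C(1+N)$ by \eqref{an}. Along almost every orbit $N$ eventually vanishes, so $|\nu|\le C$. Thus $\nu\in\M$ and $T(\alpha,w)=(\Ca\nu,0)$.
\end{proof}

Choose a subspace $\M_0\subset\M$ that $\Theta$ maps isomorphically onto $\Theta(\M)$. Choose $F\subset\E$ that $\ell$ maps isomorphically onto a complement of $\Theta(\M)$. Then $\dim F\le\kappa$, with equality if $\M=0$. No non-zero element of $F$ is horizontal, and
\begin{equation}\label{iso}
C_0\times F\times\M_0\to C_0\times\C^\kappa,\qquad(\alpha,t,\nu)\mapsto T(\alpha,\chi t)-(\Ca\nu,0)
\end{equation}
is an isomorphism.

\section{The nonlinear equation}

\subsection{Quasiconformal deformations}

Let $\mu$ be supported in $\ol U_4$, with $\|\mu\|_\infty\le k_0$ for a small constant $k_0$. Let $\phi(z)=z+O(1/z)$ solve $\db\phi=\mu\,\partial\phi$. We use the following standard facts \cite{AIM}. The maps $\phi^{\pm1}$ are H\"older with exponent close to one. The map $\phi$ depends holomorphically on $\mu$ in the uniform norm, and so do $\partial\phi$ and $1/\partial\phi$ in $L^p(U_5)$. Put
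\[
\DD u=\frac{\db u-\mu\,\partial u}{\partial\phi},\qquad\Ca_\mu\nu=\Ca(I-\mu\mathcal B)^{-1}(\nu\,\partial\phi),
\]
where $\mathcal B$ is the Beurling transform. Then $\Ca_\mu\nu$ is the solution of $\DD u=\nu$ that vanishes at $\infty$. It is also the derivative of $\phi$ with respect to $\mu$ in the direction $\nu$. The operator $\Ca_\mu$ is bounded from $L^{p/2}(\ol U_4)$ to the functions in $C_0$ with H\"older exponent $1-6/p$, and it depends holomorphically on $\mu$.

Suppose that $f^*\mu=\mu$ on $U_r$. Then $h=\phi\circ f\circ\phi^{-1}$ is holomorphic on $\phi(U_r)$, and it depends holomorphically on $\mu$. The operator $\DD$ is a derivation that annihilates holomorphic functions of $\phi$. The chain rule gives
\begin{equation}\label{chain}
\frac{\DD(u\circ f)}{h'\circ\phi}=f^*\DD u\quad\text{on }U_r.
\end{equation}

\begin{lemma}\label{linear}
Let $3\le r-2\eta<r\le4$, and let $\mu$ be invariant on $U_r$. Let $g\in H^\infty(U_5)$ satisfy $\|g-f\|\le k_0$. Suppose that $e=g-h$ satisfies $|e|\le\eps\le k_0\eta^{10}$ on $\phi(U_r)$. Then there are $t\in F$ and a continuous $u$, supported in $\ol U_4$, such that
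\[
u\circ f-(h'\circ\phi)\,u=(e+t)\circ\phi\quad\text{and}\quad f^*\DD u=\DD u\qquad\text{on }U_{r-2\eta},
\]
with $\|t\|\le C\eps$ and $\|u\|_\infty+\|\DD u\|_p\le C\eta^{-3}\eps$. They depend holomorphically on $(\mu,g)$ and vanish when $e=0$.
\end{lemma}

\begin{proof}
For $v$ holomorphic on $\phi(U_r)$, write $b(u,v)=(u\circ f-v\circ\phi)/(h'\circ\phi)$. Define
\[
T_\mu(u,v)=\big(u-\Ca_\mu S(\DD\chi\cdot b(u,v)),\ \Gamma_\mu(u,v)\big),
\]
where $\Gamma_\mu$ is defined like $\Gamma$, using the jets of $v$ at $\phi(c_j)$. The operator $S$ does not depend on $\mu$. So $(u,t,\nu)\mapsto T_\mu(u,t)-(\Ca_\mu\nu,0)$ converges in norm to the isomorphism \eqref{iso} as $\|\mu\|_\infty\to0$. For small $k_0$ we can therefore solve
\[
T_\mu(u_0,e+t)=(\Ca_\mu\nu,0)
\]
with $(u_0,t,\nu)$ of norm $O(\eps)$. Put $v=e+t$. By \eqref{chain}, the proof of Lemma \ref{encode} applies in the coordinate $\phi$. It gives $u_0=\chi\,b(u_0,v)$. Also $\|\DD u_0\|_p\le C\eps$.

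It remains to extend the solution to $U_{r-2\eta}$. Let $\chi_1$ be an $\eta^{-1}$-Lipschitz cutoff that equals $1$ on $U_{r-2\eta}$ and is supported in $\ol U_{r-\eta}$. Set
\[
\psi=(\chi_1-\chi)\,b(u_0,v),\qquad L_1u=\chi_1\frac{u\circ f}{h'\circ\phi},\qquad\beta=\sum_{k\ge0}L_1^k\psi.
\]
The function $\psi$ is supported in $A=\ol U_4\setminus U_1$. The set $\phi(U_r)$ contains a disk of radius $\asymp\eta^2$ about each point of $\phi(\ol U_{r-\eta})$. So $|e'|\le C\eps\eta^{-2}$ at these points, and $h'\circ\phi$ is bounded below on $A\cap\ol U_{r-\eta}$. Hence $\|\psi\|_\infty\le C\eps$ and $\|\DD\psi\|_p\le C\eta^{-1}\eps$.

Consider an orbit $z_0,\dots,z_k$ in $\ol U_{r-\eta}$ that ends with its $j$th visit to $A$. By (T2), for a small constant $a>0$ the successive pullbacks of $B(z_k,a\eta)$ stay in $U_r$. By \eqref{der}, the last one has diameter $O(\vartheta^{j/2})$. Applying $\phi$ and Cauchy's estimate gives
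\[
|(h^k)'(\phi(z_0))|^{-1}\le C\eta^{-2}\vartheta^{j/4}.
\]
So the partial sums of $\beta$ are $O(\eta^{-2}\eps)$. As in Lemma \ref{series}, \eqref{chain} and \eqref{green} show that the series converges uniformly and that $\|\DD\beta\|_p\le C\eta^{-3}\eps$.

The function $u=u_0+\beta$ satisfies $u=\chi_1b(u,v)$. Together with \eqref{chain}, this gives both identities. Every step is holomorphic in $(\mu,g)$ and linear in $e$.
\end{proof}

\subsection{The Newton scheme}

\begin{proposition}\label{newton}
Let $g_s\in H^\infty(U_5)$ depend holomorphically on $s\in\mathbb D^2$, with $\|g_s-f\|\le\eps$ and $\eps$ small. For $s\in\frac12\mathbb D^2$, there are $\tau_s\in F$ and quasiconformal maps $\phi_s$, both holomorphic in $s$, such that
\[
(g_s+\tau_s)\circ\phi_s=\phi_s\circ f\quad\text{on }U_3.
\]
Both $\tau_s$ and the Beltrami coefficient of $\phi_s$ are $O(\eps^{2/3})$. If $g_s=f$, then $\tau_s=0$ and $\phi_s=\mathrm{id}$.
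\end{proposition}

\begin{proof}
Let $\eta_i=2^{-i-2}$, and define
\[
r_0=4,\quad r_{i+1}=r_i-2\eta_i,\qquad R_0=1,\quad R_{i+1}=R_i-\eta_i.
\]
At stage $i$ we have $\mu_s$ and $\tau_s$, holomorphic on $R_i\mathbb D^2$. The coefficient $\mu_s$ is invariant on $U_{r_i}$, and the error $e=g_s+\tau_s-h_s$ is at most $\eps_i$ on $\phi_s(U_{r_i})$. We start from $\mu=0$, $\tau=0$ and $\eps_0=\eps$.

Apply Lemma \ref{linear} to $g=g_s+\tau_s$, obtaining $t_s$ and $u_s$. Expand $\nu_s=\DD u_s=\sum_J\nu_Js^J$, and set $\nu^*=\sum_J|\nu_J|R_{i+1}^{|J|}$. By Cauchy's estimates,
\[
\|\nu^*\|_p\le\zeta:=C\eta_i^{-5}\eps_i.
\]
The function $\nu^*$ does not depend on $s$, and $\nu^*\circ f=\nu^*$ on $U_{r_{i+1}}$. Hence the truncation
\[
\tilde\nu_s=\nu_s\cdot1_{\{\nu^*\le\zeta^{2/3}\}}
\]
is holomorphic in $s$ and invariant on $U_{r_{i+1}}$. On $R_{i+1}\mathbb D^2$ it satisfies
\[
\|\tilde\nu_s\|_\infty\le\zeta^{2/3},\qquad\|\nu_s-\tilde\nu_s\|_{p/2}\le\zeta^{-2/3}\|\nu^*\|_p^2\le\zeta^{4/3}.
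\]

Replace $\mu$ by $\mu+\tilde\nu$ and $\tau$ by $\tau+t$. The new quasiconformal map is
\[
\tilde\phi=\phi+\Ca_\mu\tilde\nu+O(\zeta^{4/3})=\phi+u+O(\zeta^{4/3}),
\]
uniformly on $\C$. On $U_{r_{i+1}}$ we have $g\circ\phi=\phi\circ f+e\circ\phi$ and $g'\circ\phi=h'\circ\phi+O(\eps_i\eta_i^{-2})$. Therefore
\begin{align*}
(g+t)\circ\tilde\phi-\tilde\phi\circ f&=(e+t)\circ\phi+(h'\circ\phi)\,u-u\circ f+O(\zeta^{4/3})\\
&=O(\zeta^{4/3}).
\end{align*}
So we may take $\eps_{i+1}=C(\eta_i^{-5}\eps_i)^{4/3}$.

For small $\eps$, these errors decay superexponentially. The increments of $\mu$ and $\tau$ then have sum $O(\eps^{2/3})$, and the hypotheses of Lemma \ref{linear} hold at every stage. Pass to the limit. If $g_s=f$, all increments at $s$ vanish.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{unique}
Let $g_s$ and $g_s+\tau_s$, for $s\in\mathbb D$, be holomorphic families that preserve $P$, with $\tau_s\in F$ and $\tau_0=0$. Then $\tau\equiv0$.
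\end{lemma}

\begin{proof}
Otherwise $\tau_s=s^kv+O(s^{k+1})$ with $v\in F\setminus\{0\}$. The continuation of $c_j$ is a simple zero of the $(d_j-1)$th derivative. So the two motions agree modulo $s^k$ at the critical points, hence along their orbits, and hence on $P$. Let $\alpha$ be the coefficient of $s^k$ in their difference. Comparing the terms of order $k$ gives \eqref{hor}. It remains to extend $\alpha$ to a quasiconformal vector field, for then $v$ is horizontal, a contradiction.

Let $P'\subset P$ be finite. The two motions define holomorphic disks in the Teichm\"uller space of $\C\setminus P'$ that agree modulo $s^k$. By the Schwarz lemma, there is a universal $s_0>0$ such that both lie in the domain of the Ahlfors--Weill section \cite{Hub} for $|s|<s_0$. This section gives two holomorphic families of Beltrami coefficients, of norm less than one, that agree modulo $s^k$. The $k$th Taylor coefficient of their difference has norm at most $2s_0^{-k}$. It is the $\db$-derivative of a vector field that extends $\alpha|_{P'}$. Now exhaust a dense subset of $P$ by finite sets and take a limit.
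\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For $g$ near $f$ in $H^\infty(U_5)$, apply Proposition \ref{newton} to the family $f+s(g-f)$, $|s|<4$, and set $\Phi(g)=\tau_1\in F$. By Lemma \ref{unique}, this does not depend on any choices.

If $g_\lambda$ is holomorphic in one variable, apply the proposition to the two-parameter family $f+s(g_\lambda-f)$. Uniqueness for each fixed $\lambda$ identifies the correction at $s=1$ with $\Phi(g_\lambda)$. So $\Phi(g_\lambda)$ is holomorphic in $\lambda$, and $\Phi$ is holomorphic because it is bounded. If $g_0=f$, it also follows that $g_\lambda+\Phi(g_\lambda)$ preserves $P$. If $g_\lambda$ itself preserves $P$, then Lemma \ref{unique} gives $\Phi(g_\lambda)=0$.

Since the constant family preserves $P$, we have $\Phi(f+t)=-t$ for small $t\in F$. So $\Sm=\Phi^{-1}(0)\cap\E$ is, near $f$, a submanifold of codimension $\dim F$, and (3) holds. Proposition \ref{newton} gives the conjugacies in (2). Over $\Sm$ the points of the critical orbits move holomorphically without new collisions, so $P$ moves holomorphically by the $\lambda$-lemma.

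Differentiating this motion shows that the vectors in $T_f\Sm$ are horizontal. By Lemma \ref{horiz}, horizontal vectors lie in $\ell^{-1}(\Theta(\M))$. This space also has codimension $\dim F$, so all three spaces coincide. This proves (1).

By (2) and (3), the germ of $\Sm$ at $f$ is independent of the choice of $U_5$. So in (4) we may assume that $\ol U_5\subset V$. Write the given conjugacy as $B\circ\phi^\mu$, where $\phi^\mu$ fixes $0$ and $1$ and $B$ is affine and close to the identity. For $|s|<2$, conjugate $f$ by $(\mathrm{id}+s(B-\mathrm{id}))\circ\phi^{s\mu}$. This gives a holomorphic family near $f$ in $H^\infty(U_5)$ that preserves $P$ and passes through $g$. Hence $\Phi(g)=0$.
\end{proof}

\part{Quasicircles}

\section{Expansion near the curve}

In this part $f:\Hq\to\Hq$ is a critical quasicircle map, and all orbits lie in a small neighborhood of $\Hq$.

Remove a point from each side $Y$ and identify what remains with the half-cylinder $\{\operatorname{Im}>0\}/\mathbb Z$. Near $\Hq$ this identification is quasisymmetric up to the boundary. For $z\in Y$, write $z=x(z)+iy(z)$, and regard $x(z)$ as a point of $\Hq$. Let $\Delta(z)$ be the distance, in this coordinate, from $z$ to the nearest $Y$-critical point. The length $|J|$ of an arc is measured in the coordinate of the side under discussion. The norm $\|Df\|$ refers to the hyperbolic metric $|dz|/y$ on the two sides.

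\subsection{One step}

Near a critical point $c$ of degree $d$, let $\iota$ be the deck transformation of $f$ that rotates by the angle $2\pi/d$.

\begin{lemma}\label{deck}
For $x\in\Hq$ near $c$ and $0<i<d$, we have $\dist(\iota^ix,\Hq)\asymp|x-c|$. If $c$ is $Y$-critical and $x\neq c$, then $\iota x$ or $\iota^{-1}x$ lies in $Y$.
\end{lemma}

\begin{proof}
Suppose that $x'\in\Hq$ satisfies $|x'-\iota^ix|\ll|x-c|$. Then $|f(x')-f(x)|\ll|f(x)-f(c)|$. By bounded turning, the arc of $\Hq$ from $f(x)$ to $f(x')$ is equally small. Its lift starting at $x$ stays in $\Hq$, so it ends at $x'$. Hence $|x'-x|\ll|x-c|$, a contradiction.

Near $c$, the set $f^{-1}(\Hq)$ consists of $2d$ arcs, which $\iota$ shifts by two places. Two of them form $\Hq$. The side $Y$ contains an even number of them, which is positive if $c$ is $Y$-critical. The second claim follows.
\end{proof}

In a coordinate where $f$ is $z^d$, the lemma gives $|f(x)-f(x')|\asymp|x-x'|\max(|x|,|x'|)^{d-1}$ on $\Hq$. So $f|_\Hq$ is quasisymmetric.

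The lemma also shows that $f$ is univalent, with values in $Y$, on the half-disk in $Y$ centered at any $x\in\Hq$ with radius a small multiple of $\Delta(x)$. Let
\[
Z_\eps=\{z\notin\Hq:y(z)\le\eps\Delta(z)\}.
\]
For small $\eps$, Schwarz reflection and Koebe's theorem show that each $z\in Z_\eps$ is on the same side as $f(z)$, and that
\begin{equation}\label{foot}
|x(f(z))-f(x(z))|\le y(f(z)).
\end{equation}

\begin{lemma}\label{gain}
If $z$ and $f(z)$ are not in $\Hq$, then $\log\|Df(z)\|\ge-Cy(f(z))^2$. If moreover $\Delta(z)$ is small, then
\[
\log\|Df(z)\|\ge a\Big(\frac{y(z)}{\Delta(z)}\Big)^2-Cy(f(z))^2
\]
for a constant $a>0$.
\end{lemma}

\begin{proof}
Let $w=f(z)$, and let $W$ be the half-disk of a fixed small radius centered at $x(w)$, on the side of $w$. It contains no critical value. So the inverse branch $\xi$ with $\xi(w)=z$ is defined on $W$. Its image avoids $f^{-1}(\Hq)$, and thus lies in the side $Y$ of $z$. At $w$, the hyperbolic density of $W$ exceeds that of the half-plane by a factor $1+O(y(w)^2)$. The Schwarz lemma gives the first inequality.

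If $\Delta(z)$ is small, Lemma \ref{deck} provides a point of $Y\cap f^{-1}(\Hq)$ at hyperbolic distance $D\le\log(\Delta(z)/y(z))+O(1)$ from $z$. The branch $\xi$ omits this point. Removing it from the half-plane multiplies the hyperbolic density at $z$ by $(\sinh l)/l$, where $l=-\log\tanh(D/2)\ge e^{-D}$. This factor is at least $1+e^{-2D}/6$.
\end{proof}

For a short arc $J$ and a nearby point $w\in Y$, let $\omega(w,J)$ be the harmonic measure, in the half-plane, of the complement of $J$. If $\omega(w,J)\le1/2$, then $y(w)\le C|J|\,\omega(w,J)$. The next estimate is a version of the almost Schwarz lemma of de Faria and de Melo \cite{dFdM}.

\begin{lemma}\label{harm}
Suppose that the arc $J'=(f|_\Hq)^{-1}(J)$ contains no $Y$-critical point. Then $f^{-1}:J\to J'$ extends to an inverse branch $\xi$ into $Y$, defined wherever $\omega(w,J)\le1/2$, and
\[
\omega(\xi(w),J')\le(1+C|J|)\,\omega(w,J).
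\]
\end{lemma}

\begin{proof}
As above, $\xi$ extends to a half-disk $W\subset Y$ of fixed radius centered at the midpoint of $J$. The harmonic function $\omega(\xi(\cdot),J')$ is at most $1$ and vanishes on $J$. So it is bounded by $\omega(\cdot,J)$ plus the harmonic measure in $W$ of the circular part of $\partial W$. At $w$, the latter is $O(y(w))$.
\end{proof}

\subsection{Real bounds}

Let $q_n$ be the denominators of the convergents of $\theta$. For $x\in\Hq$, let $m_n(x)$ be the length of the short arc from $x$ to $f^{q_n}(x)$. Let $I_n^k(x)$ be the arc from $f^{-kq_n}(x)$ to $f^{kq_n}(x)$ through $x$. We use two standard facts about rotations.
\begin{itemize}
\item Any $q_n+q_{n+1}$ consecutive images of the arc from $x$ to $f^{q_n}(x)$ cover $\Hq$.
\item For fixed $k$, any $O(q_{n+1})$ consecutive images of $I_n^k(x)$ have bounded overlap.
\end{itemize}
The next lemma is the Herman--\'Swi\k{a}tek estimate, extended to quasicircles by Petersen \cite{Pe04}. We include the short proof.

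\begin{lemma}\label{real}
For large $n$ and all $x\in\Hq$, we have $m_n(x)\asymp m_n(f^{q_n}(x))$. Hence $m_n\asymp m_n(x)$ on $I_n^k(x)$ for each fixed $k$.
\end{lemma}

\begin{proof}
Write $g=f^{q_n}|_\Hq$. Let $\lambda(x)$ be the hyperbolic length of $[x,g(x)]$ in the interval $[g^{-1}(x),g^2(x)]$. It is bounded exactly when $m_n(x)$ is at most a bounded multiple of both $m_n(g^{-1}(x))$ and $m_n(g(x))$.

Letting $w$ tend to $J$ in Lemma \ref{harm} shows that a non-critical pullback multiplies hyperbolic lengths in $J$ by at most $1+C|J|$. At a critical pullback, bounded lengths stay bounded by quasisymmetry. By bounded overlap, a bound on $\lambda(x)$ therefore gives a bound on $\lambda(f^{-j}(x))$ for $j=O(q_{n+1})$.

Let $x_0$ minimize $m_n$. Then $\lambda$ is bounded at $x_0$, and so at $g^{-1}(x_0)$ and $g^{-2}(x_0)$. Thus $m_n$ is comparable to its minimum at these points, and hence on the whole arc $[g^{-2}(x_0),g^{-1}(x_0)]$. So $\lambda$ is bounded on this arc. Every point enters it within $q_n+q_{n+1}$ steps.
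\end{proof}

\subsection{Long orbits}

Call $z\in Y$ \emph{$n$-critical} if $I_n^2(x(z))$ contains a $Y$-critical point. In that case $\Delta(z)\le Cm_n(x(z))+y(z)$. Put $t_n(z)=y(z)/m_n(x(z))$.

\begin{lemma}\label{stretch}
There are constants $t_0,C>0$ and a sequence $\delta_n\to0$ such that the following holds for small $\eps$ and large $n$. Let $z_0,\dots,z_k$ be an orbit off $\Hq$ with $t=t_n(z_k)\le t_0$. Suppose that $z_0,\dots,z_{k-1}$ lie in $Z_\eps$ and are not $n$-critical. Then
\[
k\le q_n+q_{n+1}\qquad\text{and}\qquad\sum_{j=0}^ky(z_j)^2\le C\delta_nt^2.
\]
\end{lemma}

\begin{proof}
All the points lie on one side $Y$. Let $J_k=I_n^1(x(z_k))$, and let $J_j$ be its preimage in $\Hq$ under $f^{k-j}$. By Lemma \ref{real}, $\omega(z_k,J_k)\le Ct$.

Suppose that $\omega(z_{j+1},J_{j+1})$ is small. By \eqref{foot}, $f(x(z_j))\in J_{j+1}$, so $x(z_j)\in J_j$. Then $J_j\subset I_n^2(x(z_j))$ contains no $Y$-critical point. The branch $\xi$ of Lemma \ref{harm} agrees along $\Hq$ with the inverse of $f$ on the half-disk about $x(z_j)$. So $\xi(z_{j+1})=z_j$, and
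\[
\omega(z_j,J_j)\le(1+C|J_{j+1}|)\,\omega(z_{j+1},J_{j+1}).
\]
The total length of $q_n+q_{n+1}$ consecutive arcs $J_j$ is bounded. So for small $t_0$, the induction runs for that many steps with $\omega(z_j,J_j)\le Ct$. It cannot run longer, since by then the arcs cover $\Hq$. Thus $y(z_j)\le Ct|J_j|$. Take $\delta_n=\max_x|I_n^1(x)|$, the maximum being over both sides.
\end{proof}

Fix $\eps$ so small that every $n$-critical point in $Z_\eps$ has $t_n\le t_0$.

\begin{proposition}\label{expand}
There is a neighborhood $U'$ of $\Hq$ such that every orbit in $U'\setminus\Hq$ has the following properties.
\begin{enumerate}
\item If it is infinite and converges to $\Hq$, then it leaves $Z_\eps$ infinitely often.
\item $\|Df^k(z_0)\|\ge1/2$ for all $k$.
\item If it is infinite, then $\|Df^k(z_0)\|\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose not. Passing to a tail, assume that the orbit stays in $Z_\eps$. Fix a large $n$. Since $y(z_j)\to0$, Lemma \ref{stretch} shows that the orbit contains $n$-critical points. Applying that lemma up to the first one gives $y(z_0)^2\le C\delta_n$. This is false for large $n$.

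(2) Fix a large $n$. Choose $U'$ so thin that $t_n\le t_0$ on it and all its points that are not $n$-critical lie in $Z_\eps$. By Lemma \ref{gain},
\[
\log\|Df^k(z_0)\|\ge a\sum_{\substack{j<k\\z_j\ n\text{-critical}}}\Big(\frac{y(z_j)}{\Delta(z_j)}\Big)^2-C\sum_{j=1}^ky(z_j)^2.
\]
Charge each term of the second sum to the first $n$-critical time $i$ with $j\le i<k$. By Lemma \ref{stretch}, the total charged to $i$ is at most
\[
C\delta_nt_n(z_i)^2\le C'\delta_n\big(y(z_i)/\Delta(z_i)\big)^2.
\]
For large $n$, this is less than half of the gain at $i$. At most $q_n+q_{n+1}+1$ terms remain, and they contribute less than $\log2$ if $U'$ is thin. Hence
\begin{equation}\label{total}
\log\|Df^k(z_0)\|\ge-\log2+\frac a2\sum_{\substack{j<k\\z_j\ n\text{-critical}}}\Big(\frac{y(z_j)}{\Delta(z_j)}\Big)^2.
\end{equation}

(3) If the sum in \eqref{total} converged, then $y/\Delta\to0$ along the $n$-critical times. By Lemma \ref{stretch}, the orbit would converge to $\Hq$. It would also eventually stay in $Z_\eps$, contradicting (1).
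\end{proof}

\begin{proposition}\label{tame}
If $\ol\Omega$ contains neither side, then $X=\Hq$ is tame.
\end{proposition}

\begin{proof}
Minimality gives $P=\Hq$, so (T1) holds.

Fix $R>0$, and choose a neighborhood $U$ so thin that the hyperbolic $3R$-neighborhood of $\ol U\setminus\Hq$ lies in $U'$. Pull back the hyperbolic ball $B_R$ of radius $R$ about the endpoint of an orbit in $\ol U\setminus\Hq$. By Proposition \ref{expand}(2), as long as the pullbacks lie in $U'$, they lie within distance $2R$ of the orbit. So they never reach $\partial U'$. They avoid the critical values, which lie on $\Hq$. Hence the inverse branch is defined on all of $B_R$. Taking $R=1$ gives (T2).

For (T3), suppose that all orbits starting in a disk $W$ stay in $\ol U$. If they all avoid $\Hq$, then the Schwarz lemma contradicts Proposition \ref{expand}(3). Otherwise, some image of $W$ contains an arc of $\Hq$. By minimality, the iterates of $f$ are then bounded near a critical point $c$. Since $f^{q_n}\to\mathrm{id}$ on $\Hq$, the same holds near $c$. This contradicts $(f^{q_n})'(c)=0$.
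\end{proof}

\section{Invariant line fields}

Let $s_n(x)=|f^{q_n}(x)-x|$, measured in the plane. By quasisymmetry, Lemma \ref{real} also holds for $s_n$.

\begin{lemma}\label{compact}
On a fixed disk about $0$, the maps
\[
\zeta\mapsto\frac{f^j(x+s_n(x)\zeta)-f^j(x)}{s_n(f^j(x))},\qquad x\in\Hq,\quad0\le j\le2q_{n+1},\quad n\text{ large},
\]
are defined and form a bounded family with no constant limits.
\end{lemma}

\begin{proof}
Put $x_i=f^i(x)$. For boundedly many $i$, the arc $I_n^2(x_i)$ contains a critical point, of some degree $d$. At such a step, $s_n(x_{i+1})\asymp s_n(x_i)^d$. So the rescaled map $f$ is close to $B((\zeta+b)^d-b^d)$, with $|B|\asymp1$ and $b=O(1)$.

Now consider a run $x_i,\dots,x_l$ with no such step. Apply Lemma \ref{harm} on both sides of $J=I_n^2(x_l)$. This extends the inverse branch of $f^{l-i}$ univalently to the points where $\omega(\cdot,J)$ is below a fixed constant. By Lemma \ref{real}, this domain contains a neighborhood of $I_n^1(x_l)$ of width $\asymp s_n(x_l)$. By Koebe's theorem, the branch has bounded distortion and derivative $\asymp s_n(x_i)/s_n(x_l)$ on a neighborhood of half that width.

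Each map in the statement is a composition of boundedly many maps of these two kinds.
\end{proof}

For a critical point $c$, write $c^{(k)}=(f|_\Hq)^k(c)$.

\begin{lemma}\label{scales}
The ratio $s_{n+1}(c)/s_n(c)$ is bounded below.
\end{lemma}

\begin{proof}
Call the ratio $\lambda$, and let $d$ be the degree of $c$. By Lemma \ref{real} and the power law at $c$,
\[
|c^{(1-q_{n+1})}-c^{(1)}|\asymp\lambda^ds_n(c^{(1)}).
\]
If $\lambda$ is small, we may apply $f^{q_{n+1}-1}$ and Lemma \ref{compact}. This gives
\[
\lambda s_n(c)=|c-c^{(q_{n+1})}|\le C\lambda^ds_n(c^{(q_{n+1})})\asymp\lambda^ds_n(c).
\]
Since $d\ge2$, $\lambda$ is bounded below.
\end{proof}

The following density point argument goes back to McMullen \cite{McM94,McM98}. For rational maps with bounded type quasicircles, see \cite{Lim23b}.

\begin{proposition}\label{nilf}
The map $f$ has no invariant line field near $\Hq$.
\end{proposition}

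\begin{proof}
Let $\nu$ be invariant near $\Hq$. The iterated preimages of $\Hq$ have zero area. So it suffices to rule out a Lebesgue point $z$ of $\nu$, with $\nu(z)\ne0$, whose orbit converges to $\Hq$ without meeting it. Replacing $z$ by an iterate, we may assume that the orbit is as close to $\Hq$ as we like.

By Proposition \ref{expand}(1), there are times $k\to\infty$ with $z_k\notin Z_\eps$. Along a subsequence, $z_k$ lies on a side $Y$ and tends to a $Y$-critical point $c$, with $r_k=|z_k-c|\asymp\dist(z_k,\Hq)$. By Lemma \ref{scales}, choose $n=n(k)$ with $s_n(c)\asymp r_k$. By Lemma \ref{deck}, there are $\iota_\pm\in\{\iota,\iota^{-1}\}$ such that the two points $w_\pm=\iota_\pm(c^{(\pm q_n)})$ lie in $Y$, at bounded hyperbolic distance from $z_k$. The map
\[
G_k=\iota_+\circ f^{2q_n}\circ\iota_-^{-1}
\]
preserves $\nu$ and sends $w_-$ to $w_+$. It has a critical point at $w_-$, because the orbit of $c^{(-q_n)}$ passes through $c$. Rescale about $c$ by the factor $1/r_k$. By Lemma \ref{compact}, a subsequence of $G_k$ converges near $\lim w_-$ to a non-constant map $G$, which is critical at that point.

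As in Proposition \ref{tame}, the inverse branch of $f^k$ along the orbit is defined on a hyperbolic ball about $z_k$, of fixed radius, that contains $w_\pm$ well inside. By Proposition \ref{expand}(3), its derivative at $z_k$ is $o(1/r_k)$. After rescaling at both ends, these branches converge along a subsequence to a univalent map $\psi$. Since $z$ is a Lebesgue point, the rescalings of $\nu$ converge in $L^1_{\mathrm{loc}}$ to $b\,\ol{\psi'}/\psi'$ with $b\ne0$.

This limit is invariant under $G$. Therefore the holomorphic function $(\psi\circ G)'/\psi'$ is real, and so it is constant. It vanishes at the critical point of $G$. Hence $G$ is constant, a contradiction.
\end{proof}

\part{Conclusion}

\section{Proofs of the remaining results}

\begin{proof}[Proof of Theorem \ref{B}]
The first part follows from Theorem \ref{A} and Propositions \ref{tame} and \ref{nilf}. For the second part, suppose that all members of the family near $f$ have such a quasicircle. Then the critical orbit stays in $\Omega$ and remains infinite. By the $\lambda$-lemma the family preserves $P$, so it lies in $\Sm$ near $f$ by Theorem \ref{A}(3).
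\end{proof}

\begin{proof}[Proof of Corollary \ref{C}\textup{(1)}]
Let $f=F_{c_*}$ and $v=\partial_cF_c|_{c_*}=f/c_*$. Suppose that $v$ is horizontal. Choose $\alpha_0$ in \eqref{hor} vanishing near $0$ and $\infty$, and set $\alpha_{n+1}=(\alpha_n\circ f-v)/f'$. These are quasiconformal vector fields on $\RS$ that agree on $\Hq$ and vanish at $0$, $1$ and $\infty$. They satisfy $\db\alpha_n=(f^n)^*\db\alpha_0$. A limit $\alpha$ of their Ces\`aro means satisfies $\alpha\circ f-f'\alpha=v$ everywhere. The differential $\db\alpha$ is invariant, and it vanishes on the basins of $0$ and $\infty$.

These two basins make up the Fatou set. Indeed, any other periodic component would be a rotation domain with boundary in $\Hq$, hence a side of $\Hq$, and each side contains $0$ or $\infty$. Since the Julia set is not the whole sphere, almost every orbit in it converges to the postcritical set \cite[Theorem 3.9]{McM94}, hence to $\Hq$. Proposition \ref{nilf} now gives $\db\alpha=0$. A holomorphic vector field on $\RS$ with three zeros vanishes. So $v=0$, which is false.
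\end{proof}

For the rest of Corollary \ref{C}, we use the following results of \cite{Lim24}. Let $f$ be unicritical with pre-periodic rotation number $\theta$.
\begin{itemize}
\item There is a compact analytic operator $\R_*$ with a hyperbolic fixed point $f_*$. Its local stable manifold $W^s$ has codimension one, and the invariant quasicircles move holomorphically over $W^s$.
\item There is an analytic operator $\R$, from the unicritical maps near $f$ to a neighborhood of $f_*$, with $\R f\in W^s$. The map $\R g$ is obtained from a first return map of $g$ by a change of variables that is holomorphic in $g$. The set described in Corollary \ref{C}(2) is $\R^{-1}(W^s)$.
\item Parametrize the local unstable manifold by $t\mapsto f_t$, so that $\R_*f_t=f_{\delta t}$. Parameters whose critical point is periodic accumulate at $t=0$, and those of a given period are isolated.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{C}\textup{(2)} and \textup{(3)}]
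Let $g_s$ be a family in $\E_f$ with $g_0=f$ and tangent vector $v$. We claim that if $D\R(v)$ is tangent to $W^s$, then $v$ is horizontal.

Let $z_k(s)$ be the critical orbit of $g_s$, and put $\alpha(z_k)=\partial_sz_k|_{s=0}$. Then $\alpha\circ f-f'\alpha=v$ along the orbit. Because $D\R(v)$ is tangent to $W^s$, the velocities of the critical orbit of $\R g_s$ are the values of a quasiconformal vector field. Undoing the change of variables, $\alpha$ agrees with a quasiconformal vector field at all but finitely many orbit points in some open arc $J\subset\Hq$.

Every $x\in\Hq$ is joined to $J$ by a forward or backward orbit segment along which $f$ is locally univalent. Indeed, the critical point occurs at most once in the full orbit of $x$ in $\Hq$. The equation $\alpha\circ f-f'\alpha=v$ transports the local extension along this segment to a neighborhood of $x$. A partition of unity gives a global quasiconformal vector field, which solves the equation on $\Hq$ by continuity. Letting $z$ tend to the critical point in $\alpha=(\alpha\circ f-v)/f'$ gives the remaining condition in \eqref{hor}. This proves the claim.

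By Theorem \ref{B}, some $v$ is not horizontal. So $\R$ is transverse to $W^s$, and $\R^{-1}(W^s)$ is a submanifold of codimension one near $f$. It contains $\Sm$, so the two coincide near $f$. This proves (2).

If $g_s$ is transverse to $\Sm$, then $\R g_s$ is transverse to $W^s$. By the inclination lemma, the images of this curve under $\R_*^n$ converge exponentially to the unstable manifold. The usual Koenigs argument, as in \cite{L99,DLS}, then gives $b\ne0$ such that
\[
\R_*^n\R\,g_{b\delta^{-n}t}\to f_t
\]
uniformly for small $t$. Choose a small $t_0\ne0$ for which $f_{t_0}$ has a periodic critical point. By Hurwitz's theorem, there are $t_n\to t_0$ at which the maps on the left have a periodic critical point. Take $s_n=b\delta^{-n}t_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The set $X$ is full and forward invariant, with $\partial X\subset P$. Classically, $P$ contains the fixed point in the Cremer case, and it contains the boundary of the Siegel disk otherwise. So $X$ contains $0$, and also the Siegel disk if there is one.

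On a disk disjoint from $X$, all inverse branches of all iterates are defined and uniformly bounded. They are therefore equicontinuous, which gives (T2). Every open set meets the basin of infinity or a preimage of the Siegel disk, which gives (T3).

By Theorem \ref{A}, $\Sm$ has codimension at most one. The multiplier of the fixed point near $0$ is holomorphic on $\Sm$. It has modulus one, because $f$ and $g\in\Sm$ are conjugate near that point, so it is constant near $f$. Thus $\Sm$ lies in the smooth hypersurface of maps with multiplier $e^{2\pi i\theta}$, and the two coincide near $f$.
\end{proof}

\section{Some remarks and conjectures}

\subsection{Maps with the same rotation number}

For general irrational $\theta$, the manifold $\Sm$ is characterized by Theorem \ref{A}(3) and (4). We have shown that it contains \emph{every} nearby map with an invariant quasicircle of rotation number $\theta$ only in the unicritical pre-periodic case. We expect the same for unicritical maps with any $\theta$. A proof seems to require bounds on the quasicircle that are uniform over a neighborhood of $f$.

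\subsection{Parameter self-similarity}

Corollary \ref{C} removes the first of the two obstacles to self-similarity identified in \cite{Lim24}. The family $\{F_c\}$ crosses the stable manifold transversally, so its rescalings converge to the unstable manifold at the universal rate. We have not proved that the rescaled bifurcation loci converge in the Hausdorff topology. That would require control of possible non-hyperbolic stable components of the unstable manifold, and this part of Lim's conjecture remains open.

\end{document}
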